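\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\usepackage{tikz}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\sgn}{sgn}

\title[Fermion parity and multiparty security]{Fermion parity superselection enhances the security of multiparty protocols}
\author{Claude}
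\date{Autonomous unpublished manuscript}
\subjclass[2020]{81P94, 81P45, 68Q12, 05E45}
\keywords{superselection rule, fermion, multiparty protocol, information-theoretic security, cosystolic expander, self-testing}

\begin{document}

\begin{abstract}
Kitaev, Mayers and Preskill proved that superselection rules do not improve the security of two-party quantum protocols, and that rules given by a compact group of bosonic symmetries do not improve it for any number of parties. They left open whether other rules can do so for more than two parties. We prove that the fermion parity rule does. We give a task for $n$ parties, with classical inputs and outputs, that is solved with perfect correctness and perfect privacy, against any number of cheaters, by sending one fermionic mode between each pair of parties. For all large $n$, every protocol that uses ordinary quantum channels between pairs of parties violates correctness or privacy by an absolute constant, whatever its number of rounds and the size of its messages. The lower bound comes from an obstruction to simulating fermions on the product of a torus with a cosystolic expander, which tolerates an error independent of the depth of the simulation.
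\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A cryptographic protocol has information-theoretic security if it withstands cheaters of unlimited computational power. Which tasks can be solved in this sense depends on the physical theory. Quantum mechanics makes key distribution possible, but it does not allow bit commitment \cite{May97,LC97}. The usual proofs of impossibility take place in \emph{unrestricted} quantum theory, where the systems of different parties are combined by the tensor product and a party can apply any unitary operator to the systems that it holds.

A superselection rule changes this setting. Every system carries a charge, and local operations must conserve it. In three dimensions of space, the charges are the irreducible representations of a compact group, and each of them is either bosonic or fermionic \cite{DR90}. In two dimensions there are also anyons. The simplest rule with nontrivial exchange statistics is \emph{fermion parity}. The systems are then fermionic modes, the field operators of different modes anticommute, and only even operators are physical.

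Popescu suggested that superselection rules might make protocols more secure; see \cite[Section~I]{KMP04}. Kitaev, Mayers and Preskill showed in two situations that a protocol subject to a superselection rule is no more secure than some unrestricted protocol \cite{KMP04}. Their first theorem allows any number of parties, and it concerns the rules given by a compact group, with fermions explicitly set aside \cite[Section~II]{KMP04}. Its proof uses a reference system in the regular representation. Their second theorem allows general rules but only two parties. They left the remaining case open.

\begin{question}[Kitaev--Mayers--Preskill {\cite[Section~IX]{KMP04}}]\label{q:KMP}
Can a superselection rule that is not covered by their first theorem enhance the security of protocols with more than two parties?
\end{question}

Their discussion of the question centers on nonabelian anyons, for which the effect of a message depends on its path and even the definition of security is unclear. For fermions this difficulty does not arise.

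The closest earlier result is due to Moradi Kalarde et al.\ \cite{MK+26}; see also \cite{MMR26}. They found correlations that three parties produce with one round of fermionic communication, on a network whose wiring is hidden from them, and that cannot be reproduced exactly with one round of qubit communication. This does not decide Question~\ref{q:KMP}. There the network is known, and the competing unrestricted protocol may use any number of rounds and may err with small probability. Encodings of fermions into qubits \cite{BK02} do not decide the question either, because they require a shared entangled state, and the party who prepares that state may be a cheater.

\subsection*{The separation theorem}
We answer Question~\ref{q:KMP} affirmatively. There are $n\geq3$ parties, numbered $1,\dots,n$. Any two are joined by private authenticated channels, and there is neither a broadcast channel nor a trusted setup. Any set of parties may cheat. Subsection~\ref{subsec:protocols} gives the details of the model.

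For distinct parties put $s(u,v):=1$ if $u<v$ and $s(u,v):=-1$ if $u>v$. A \emph{cycle} is a sequence $C=(v_1,\dots,v_\ell)$ of $\ell\geq3$ distinct parties, with indices modulo $\ell$. Its \emph{sign} is
\begin{equation}\label{eq:sign}
\sgn(C):=-\prod_{k=1}^{\ell}s(v_k,v_{k+1})\,s(v_{k-1},v_{k+1}).
\end{equation}
The sign is unchanged when $C$ is rotated or reversed. For example, every triangle has sign $1$, and $(1,2,4,3)$ has sign $-1$.

\begin{definition}\label{def:task}
In the \emph{cycle task}, the input of the party $v$ is a set $q_v$ of two other parties, and its output is a number $y_v\in\{1,-1\}$. The inputs \emph{fit} the cycle $(v_1,\dots,v_\ell)$ if $q_{v_k}=\{v_{k-1},v_{k+1}\}$ for every $k$. A protocol for the cycle task is \emph{$\varepsilon$-secure} if the following conditions hold for every strategy of the cheaters.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \emph{Correctness.} If the inputs fit a cycle $C$ of honest parties, then $\prod_{v\in C}y_v=\sgn(C)$ with probability at least $1-\varepsilon$.
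\item \emph{Privacy.} If all the parties except $v$ cheat, then their final states for any two inputs of $v$ are at trace distance at most $\varepsilon$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
The cycle task separates fermionic protocols from unrestricted protocols.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $n\geq3$ it has a $0$-secure fermionic protocol. This protocol has one round, in which one mode is sent between each pair of parties.
\item There are constants $n_0$ and $\varepsilon_0>0$ such that, for every $n\geq n_0$, it has no $\varepsilon_0$-secure unrestricted protocol.
\end{enumerate}
\end{theorem}

The constants in part~(b) depend neither on the number of rounds nor on the dimensions of the systems. When nobody cheats, qubits reproduce the fermionic protocol exactly (Remark~\ref{rem:honest}), so the difference between the two theories is one of security. The advantage comes from the exchange statistics available to the honest parties, and the proof of part~(a) uses only that the cheaters cannot act on modes that they do not hold.

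Our $n_0$ is large and our $\varepsilon_0$ is small, and we do not estimate them. We make no claim about protocols with a broadcast channel or about anyons in the plane. Many cheaters are needed for a separation of this kind, because classical private channels already suffice for secure computation when fewer than a third of the parties cheat \cite{BGW88}.

\subsection*{The main obstruction}
We deduce Theorem~\ref{thm:main}(b) from a statement about large networks without cheaters. Let $\Lambda$ be a finite graph with an \emph{orientation}, that is, a sign $s(u,v)=-s(v,u)$ for every pair of adjacent vertices. A \emph{short cycle} is a sequence $C=(v_1,\dots,v_\ell)$ of distinct, pairwise adjacent vertices with $3\leq\ell\leq6$. Its sign is again given by \eqref{eq:sign}. A \emph{strategy of range $T$} on $\Lambda$ consists of a state $\psi\in\bigotimes_v\cH_v$ of range $T$ (Subsection~\ref{subsec:range}) and of a self-adjoint unitary $O^v(\{u,w\})$ on $\cH_v$ for all pairwise adjacent $u$, $v$, $w$. Every state produced from a product state by $T$ rounds of quantum communication along the edges has a purification of range $T$. For a short cycle $C$ put
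\begin{equation}\label{eq:LC}
L_C:=\sgn(C)\prod_{k=1}^{\ell}O^{v_k}(\{v_{k-1},v_{k+1}\}).
\end{equation}
If the observables in \eqref{eq:LC} are measured, the product of the outcomes differs from $\sgn(C)$ with probability $\|L_C\psi-\psi\|^2/4$.

\begin{theorem}\label{thm:network}
There are an integer $\Delta$ and a number $\eta>0$ with the following property. For every $T\geq1$ there is a finite graph $\Lambda$ of maximal degree at most $\Delta$ such that, for every orientation of $\Lambda$ and every strategy of range $T$, some short cycle $C$ satisfies $\|L_C\psi-\psi\|>\eta$.
\end{theorem}

The essential feature is that $\Delta$ and $\eta$ do not depend on $T$. To pass to Theorem~\ref{thm:main}(b) we use the covering argument of Fischer, Lynch and Merritt \cite{FLM86}, in which the cheaters simulate a large network around a few honest parties. Privacy then allows each party to change its input after the communication has ended, as in \cite{May97,LC97,Lo97}, and this produces the observables of a strategy.

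The proof of Theorem~\ref{thm:network} combines three arguments. First, a strategy that passes all the tests yields operators that satisfy the relations of the Bravyi--Kitaev encoding \cite{BK02}, and a state that nearly satisfies each of its loop constraints. The exact operators are obtained by the averaging construction of Gowers and Hatami \cite{GH17}. Second, on a two-dimensional lattice a state of short range cannot satisfy the constraints of two suitable large loops. This fact is known. It rests on the junction of three strings of Levin and Wen \cite{LW03}, and it was proved by Li, Lee and Yoshida \cite{LLY24}, who adapted an argument of Bravyi; see also \cite{Gua25}. We include a proof of the version that we need. By itself it only shows that some elementary loop fails with probability at least of order $T^{-2}$.

The third argument removes the dependence on $T$. We replace each lattice site by a copy of a large cosystolic expander \cite{KKL16,EK24}. Within each copy the proportion of violated constraints concentrates near its mean. Cosystolic expansion then removes all the violations from one layer, by a correction that involves only neighboring copies. The idea of removing sparse violations before invoking fermionic statistics appears in \cite{ZC+25}, for thermal states in three dimensions. Here the violations are those of an arbitrary state of finite range. Depth lower bounds that tolerate a constant error are also known for Hamiltonians built from good quantum codes \cite{ABN23}. Our application requires constraints that fermions can satisfy in one round.

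Section~\ref{sec:prelim} describes the model and the tools, and Section~\ref{sec:fermions} proves Theorem~\ref{thm:main}(a). Section~\ref{sec:torus} treats the torus, and Section~\ref{sec:product} its product with an expander. Section~\ref{sec:tests} proves Theorem~\ref{thm:network}, and Section~\ref{sec:cheaters} proves Theorem~\ref{thm:main}(b).

%======================================================================
\section{Preliminaries}\label{sec:prelim}

All Hilbert spaces are finite-dimensional and all graphs are finite and simple. The adjoint of an operator $X$ is $X^*$, and $\ii$ is the imaginary unit. Apart from standard facts about the fidelity, the one result that we use without proof is Theorem~\ref{thm:expanders}.

\subsection{Protocols}\label{subsec:protocols}

An \emph{unrestricted protocol} runs for a fixed finite number $T$ of synchronous rounds. Each party starts with its classical input and with registers in a fixed state, uncorrelated with those of the other parties. In each round it applies to its registers a quantum channel, which may depend on its input, and it sends a register of prescribed dimension to every other party. After the last round it obtains its output by a measurement. The number of rounds and the dimensions are arbitrary.

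The cheaters are chosen before the execution. They pool their systems and apply arbitrary operations to them, and in each round they may wait for their incoming messages before sending their own. They have no access to the messages between honest parties. A missing message is replaced by a fixed state.

A \emph{fermionic protocol} is defined in the same way, with finite sets of fermionic modes as registers \cite{BK02}. The annihilation operators of the modes satisfy $b_jb_k+b_kb_j=0$ and $b_jb_k^*+b_k^*b_j=\delta_{jk}$. An operator on a set of modes is \emph{even} if it is a linear combination of products of an even number of their operators $b_j$ and $b_j^*$. A party, or the coalition of cheaters, can adjoin empty modes, discard modes, and apply even unitaries and even projective measurements to the modes that it holds. Sending a mode changes its owner. Even operators on disjoint sets of modes commute.

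\subsection{States of finite range}\label{subsec:range}

Consider a tensor product $\bigotimes_x\cH_x$ indexed by the points of a finite metric space, which we call \emph{sites}. Graphs carry the path metric unless we say otherwise. Let $N_R(A)$ be the closed $R$-neighborhood of a set of sites $A$. A unitary $U$ has \emph{range $R$} if $UXU^*$ and $U^*XU$ are supported in $N_R(A)$ whenever $X$ is supported in $A$. A \emph{state of range $R$} is a vector $U\Omega$, where $U$ has range $R$ and $\Omega=\bigotimes_x\Omega_x$ is a product of unit vectors.

Ranges add under composition, and a tensor product of unitaries on single sites has range $0$. Applying isometries $\cH_x\to\cH_x\otimes\cK_x$ to a state of range $R$ gives a state of range $R$, since such an isometry adjoins a fixed vector and then applies a unitary. A product of commuting unitaries, each supported on two sites at distance $1$, has range $1$. If $\psi$ has range $R$ and the supports of $X$ and $X'$ are at distance greater than $2R$, then
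\begin{equation}\label{eq:factorization}
\langle\psi,XX'\psi\rangle=\langle\psi,X\psi\rangle\,\langle\psi,X'\psi\rangle ,
\end{equation}
because $U^*XU$ and $U^*X'U$ have disjoint supports.

\subsection{Loop operators}\label{subsec:loops}

Let $Y$ be a connected graph with an orientation $s$, and with a Hilbert space at each vertex. A \emph{Clifford system} on $Y$ assigns to every ordered pair $(u,v)$ of adjacent vertices a self-adjoint unitary $c_{uv}$ supported at $u$, such that $c_{uv}c_{uw}=-c_{uw}c_{uv}$ for $v\neq w$. Operators supported at different vertices commute. Following \cite{BK02,SBMW19}, for an edge $uv$ and for a walk $(v_0,\dots,v_\ell)$ we put
\[
A_{uv}:=s(u,v)\,c_{uv}c_{vu},\qquad B(v_0,\dots,v_\ell):=\ii^{\,\ell}A_{v_0v_1}\cdots A_{v_{\ell-1}v_\ell}.
\]
We regard a cycle of $Y$, with distinct vertices, as a closed walk. Let $Z_1(Y)$ be the cycle space of $Y$ over $\F_2$.

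\begin{lemma}\label{lem:loops}
The operators of a Clifford system have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For a cycle $C=(v_1,\dots,v_\ell)$ of $Y$, the operator $B(C)$ is the self-adjoint unitary
\begin{equation}\label{eq:loop}
B(C)=-\prod_{k=1}^{\ell}s(v_k,v_{k+1})\,\ii\,c_{v_kv_{k-1}}c_{v_kv_{k+1}} .
\end{equation}
\item The map $C\mapsto B(C)$ extends to a homomorphism from $Z_1(Y)$ to the unitary group. In particular, the operators $B(C)$ commute.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Collect the factors of $A_{v_1v_2}\cdots A_{v_\ell v_1}$ at each vertex. They occur in the order shown in \eqref{eq:loop}, except at $v_1$, where the order is reversed. The factors in \eqref{eq:loop} are self-adjoint unitaries on different sites.

(b) The map $B$ is multiplicative under concatenation, and $B(u,v,u)=1$. Hence it defines a homomorphism on the fundamental groupoid of $Y$. The operator $A_{uv}$ anticommutes with the operator of an edge that has exactly one endpoint in $\{u,v\}$, and it commutes with those of the other edges. A closed walk has an even number of steps of the first kind, so its operator commutes with every $A_{uv}$. Therefore, on closed walks, $B$ is independent of the base point and factors through $H_1(Y;\Z)$. This group is generated by cycles, whose images have square $1$ by (a). Thus $B$ factors through $H_1(Y;\Z)\otimes\F_2=Z_1(Y)$.
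\end{proof}

\subsection{Cosystolic expanders}\label{subsec:expanders}

For a simplicial complex $K$, let $C^j(K)$ be the space of $j$-cochains over $\F_2$, let $\delta$ be the coboundary map, and let $|\alpha|$ be the number of simplices on which the cochain $\alpha$ is nonzero.

\begin{theorem}[Kaufman--Kazhdan--Lubotzky \cite{KKL16}, Evra--Kaufman \cite{EK24}]\label{thm:expanders}
There are an integer $D\geq1$, numbers $\kappa\geq1$ and $0<\mu\leq1$, and connected two-dimensional simplicial complexes $K$ with an arbitrarily large finite number $N$ of vertices, such that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every vertex belongs to at most $D$ simplices.
\item For $j=0,1$, every $\beta\in\delta C^j(K)$ equals $\delta\alpha$ for some $\alpha\in C^j(K)$ with $|\alpha|\leq\kappa|\beta|$.
\item Every $1$-cocycle $\alpha$ with $|\alpha|\leq\mu N$ is a coboundary.
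\end{enumerate}
\end{theorem}

The complexes are the $2$-skeletons of three-dimensional Ramanujan complexes of a fixed large thickness; see \cite[Definition~1.7 and Corollary~1.12]{EK24}, with the numbering of the arXiv version. The statement there uses weighted norms. For pure complexes of bounded degree the weight of every simplex lies between two constant multiples of $1/N$, which gives the form above. The constants $D$, $\kappa$ and $\mu$ are fixed from now on.

%======================================================================
\section{The fermionic protocol}\label{sec:fermions}

In this section each pair of parties shares a pair of Majorana operators, and each party measures the product of the two that its input selects.

For every pair $u<v$, the party $u$ takes two empty modes, with annihilation operators $b$ and $b'$. By an even unitary it prepares the state $\xi:=2^{-1/2}(1+b^*b'^*)|0\rangle$. It keeps the first mode and sends the second to $v$. Put
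\[
\gamma_{uv}:=b+b^*,\qquad \gamma_{vu}:=\ii\,(b'-b'^*).
\]
If $u$ cheats, then $b'$ denotes the mode that $v$ actually receives. Thus $\gamma_{vu}$ acts on a mode held by $v$, for every honest $v$ and every $u\neq v$. These operators are pairwise anticommuting self-adjoint unitaries. On the input $\{u,w\}$, the party $v$ measures the even observable
\begin{equation}\label{eq:honest-observable}
s(u,w)\,\ii\,\gamma_{vu}\gamma_{vw},
\end{equation}
which is symmetric in $u$ and $w$, and it outputs the result.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}(a)}]
\emph{Step 1. Pairs of honest parties.} Let $u<v$ be honest. Both $(b+b^*)\xi$ and $(b'^*-b')\xi$ are equal to $2^{-1/2}(b^*+b'^*)|0\rangle$, and hence $\ii\gamma_{uv}\gamma_{vu}\xi=\gamma_{uv}^2\xi=\xi$. These two modes are never held by a cheater. Every operation of the cheaters, and every other preparation of the honest parties, therefore commutes with $\ii\gamma_{uv}\gamma_{vu}$. Consequently, just before the final measurements, $\ii\gamma_{uv}\gamma_{vu}$ acts on the state as the scalar $s(u,v)$ for all distinct honest $u$ and $v$.

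\emph{Step 2. Correctness.} Suppose that the inputs fit a cycle $C=(v_1,\dots,v_\ell)$ of honest parties. The observables \eqref{eq:honest-observable} of different parties commute. Moving the first Majorana operator past the other $2\ell-1$ gives
\[
\prod_{k=1}^{\ell}\ii\,\gamma_{v_kv_{k-1}}\gamma_{v_kv_{k+1}}=-\prod_{k=1}^{\ell}\ii\,\gamma_{v_kv_{k+1}}\gamma_{v_{k+1}v_k}.
\]
By Step~1 and \eqref{eq:sign}, the product of the measured observables acts on the state as $\sgn(C)$. Hence the product of the outputs is $\sgn(C)$ with probability $1$.

\emph{Step 3. Privacy.} A party uses its input only to choose its final measurement. The projections of this measurement commute with every observable of the cheaters, so the expectations of these observables do not depend on the input.
\end{proof}

\begin{remark}\label{rem:honest}
Order the modes so that those held at the end by each party are consecutive. The Jordan--Wigner transformation then sends the even operators of a party to operators on its own qubits. If nobody cheats, one party can prepare the transformed state and distribute the qubits, and the outputs have exactly the fermionic distribution. Correctness against cheaters, without privacy, can even be obtained classically. Every party sends its input to all the others. Each member of a fitted cycle $C$ of honest parties then knows $C$, the smallest member outputs $\sgn(C)$, and the others output $1$.
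\end{remark}

%======================================================================
\section{Three strings on a torus}\label{sec:torus}

For an integer $R\geq1$, let $P_R$ be the square lattice on $(\Z/28R\Z)^2$, with its vertices, edges and unit squares. In this section the vertices carry the maximum metric. Put $L:=7R$ and
\[
Q_+:=[-L,0]\times[0,L],\qquad Q_-:=[-L,0]\times[-L,0].
\]
The next lemma is a version of the obstruction in \cite{LLY24}.

\begin{lemma}\label{lem:torus}
For every orientation of $P_R$, every Clifford system on it and every state $\psi$ of range $R$,
\[
\max_{\pm}\|B(\partial Q_\pm)\psi-\psi\|^2\geq\tfrac16 .
\]
\end{lemma}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.9]
\draw[dashed] (0,1.5)--(-1.5,1.5)--(-1.5,-1.5)--(0,-1.5);
\draw[very thick] (-1.5,0)--(0,0);
\draw[very thick] (0,-1.5)--(0,1.5);
\fill (-1.5,0) circle (2pt) (0,1.5) circle (2pt) (0,-1.5) circle (2pt) (0,0) circle (2pt);
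\node[left] at (-1.5,0) {$p_0$};
\node[right] at (0,1.5) {$p_+$};
\node[right] at (0,-1.5) {$p_-$};
\node[right] at (0,0) {$(0,0)$};
\node at (-.75,.75) {$Q_+$};
\node at (-.75,-.75) {$Q_-$};
\end{tikzpicture}
\caption{The three arms, in solid lines, and the two outer paths, in dashed lines.}
\label{fig:arms}
\end{figure}

\begin{proof}
Let $\zeta$ be the maximum in the statement, and write $\psi=U\Omega$ as in Subsection~\ref{subsec:range}. Consider the three straight arms from the origin to $p_0:=(-L,0)$ and $p_\pm:=(0,\pm L)$ (Figure~\ref{fig:arms}). For $j\in\{0,+,-\}$, the edges of the arm $j$ contribute one Clifford operator $c_j$ at the origin. Let $m_j$ be the product, in a fixed order, of their other Clifford operators, and put
\[
M_\pm:=m_0\,(c_0c_\pm)\,m_\pm .
\]
This is a tensor product of unitaries on the sites of the \emph{inner path} from $p_0$ to $p_\pm$ through the origin. Up to a phase it is the product of the edge operators along that path. The other two sides of $Q_\pm$ form the \emph{outer path}. Hence $B(\partial Q_\pm)=M_\pm'^{\,*}M_\pm$ for a unitary $M'_\pm$ supported on the outer path. The vectors
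\[
\varphi_\pm:=U^*M_\pm U\Omega,\qquad \varphi'_\pm:=U^*M'_\pm U\Omega
\]
satisfy $\|\varphi_\pm-\varphi'_\pm\|^2\leq\zeta$.

\emph{Step 1. A string changes the state only near its ends.} Put $I_j:=N_R(\{p_j\})$. Let $\Pi_\pm$ be the projection onto the vectors $\Omega_x$ at all the sites outside the $R$-neighborhood of the inner path, and define $\Pi'_\pm$ in the same way for the outer path. Then $\Pi_\pm\varphi_\pm=\varphi_\pm$ and $\Pi'_\pm\varphi'_\pm=\varphi'_\pm$. The two neighborhoods intersect in $I_0\cup I_\pm$, so $\Pi''_\pm:=\Pi'_\pm\Pi_\pm$ is the projection onto the vectors $\Omega_x$ outside $I_0\cup I_\pm$. We obtain
\begin{equation}\label{eq:ends}
\|(1-\Pi''_\pm)\varphi_\pm\|^2=\|(1-\Pi'_\pm)(\varphi_\pm-\varphi'_\pm)\|^2\leq\zeta .
\end{equation}

\emph{Step 2. The ends are almost pure.} The state $\varphi_\pm$ has range $2R$, and $I_0$ and $I_\pm$ are at distance $5R$. By \eqref{eq:factorization}, the reduced state of $\varphi_\pm$ on $I_0\cup I_\pm$ is a product $\rho_0\otimes\rho_\pm$. The factor $\rho_0$ is the same for both signs. Indeed, if $X$ is supported in $I_0$, then $UXU^*$ is supported in $N_{2R}(\{p_0\})$, where the factors of $M_+$ and $M_-$ agree.

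The operator $\rho_0\otimes\rho_\pm$ dominates the reduced operator of $\Pi''_\pm\varphi_\pm$. The latter has rank at most one, and its trace is at least $1-\zeta$ by \eqref{eq:ends}. Hence each $\rho_j$ has a unit eigenvector $\omega_j$ with eigenvalue at least $1-\zeta$. The projection $\Pi''_\pm$ and the projections onto $\omega_0$ and $\omega_\pm$ commute, and each has expectation at least $1-\zeta$ in $\varphi_\pm$. Their product therefore has expectation at least $1-3\zeta$. Choose unitaries $V_j$ supported in $I_j$ that send $\bigotimes_{x\in I_j}\Omega_x$ to $\omega_j$. We have shown that
\begin{equation}\label{eq:overlap}
|\langle V_0V_\pm\Omega,\varphi_\pm\rangle|^2\geq1-3\zeta .
\end{equation}

\emph{Step 3. Two anticommuting unitaries.} Put $\widetilde m_j:=UV_j^*U^*m_j$ and $X_\pm:=\widetilde m_0\,(c_0c_\pm)\,\widetilde m_\pm$. The three operators $\widetilde m_j$ have pairwise disjoint supports, which avoid the origin. Since $c_0c_+$ and $c_0c_-$ anticommute, so do $X_+$ and $X_-$. Moreover, $\langle\psi,X_\pm\psi\rangle$ is the inner product in \eqref{eq:overlap}. Multiply $X_\pm$ by phases so that $x_\pm:=\langle\psi,X_\pm\psi\rangle\geq0$. The self-adjoint contractions $H_\pm:=(X_\pm+X_\pm^*)/2$ anticommute, and hence $(x_+H_++x_-H_-)^2\leq x_+^2+x_-^2$. The expectation of $x_+H_++x_-H_-$ in $\psi$ is $x_+^2+x_-^2$, so this number is at most $1$. By \eqref{eq:overlap} we get $2(1-3\zeta)\leq1$.
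\end{proof}

%======================================================================
\section{The product of a torus with an expander}\label{sec:product}

Let $P$ be one of the tori of Section~\ref{sec:torus}, and let $K$ be one of the complexes of Theorem~\ref{thm:expanders}, with $N$ vertices and a chosen vertex $w_0$. Let $Y$ be the $1$-skeleton of the cell complex $P\times K$. Its degree is at most $D+4$. The two-dimensional cells, which we call \emph{faces}, are of three kinds: a vertex of $P$ times a triangle of $K$, an edge times an edge, and a square of $P$ times a vertex of $K$.

A function $f$ from the faces to $\F_2$ thus consists of cochains $f_x\in C^2(K)$, $f_e\in C^1(K)$ and $f_\sigma\in C^0(K)$, indexed by the vertices $x$, the edges $e$ and the squares $\sigma$ of $P$. In the same way, a function $a$ on the edges of $Y$ consists of cochains $a_x\in C^1(K)$ and $a_e\in C^0(K)$. We say that $f$ is \emph{exact} if, for some $a$, its value on every face is the sum of $a$ over the boundary. In components,
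\begin{equation}\label{eq:components}
f_x=\delta a_x,\qquad f_e=\delta a_e+a_x+a_y\quad(e=xy),\qquad f_\sigma=\sum_{e\subset\sigma}a_e .
\end{equation}
Put $\theta:=\mu/(14\kappa^2)$. We say that $f$ is \emph{sparse} if $|f_\pi|\leq\theta N$ for every cell $\pi$ of $P$.

\begin{lemma}\label{lem:decoder}
For every edge $e=xy$ of $P$ there is a function $r_e(f)\in\F_2$ that depends only on $f_x$, $f_y$ and $f_e$, such that every exact and sparse $f$ satisfies
\[
f_\sigma(w_0)=\sum_{e\subset\sigma}r_e(f)\qquad\text{for every square $\sigma$ of $P$.}
\]
\end{lemma}

\begin{proof}
For every coboundary of $K$ of degree $1$ or $2$, fix a primitive of minimal size. For a cochain that is not a coboundary, let the fixed primitive be $0$. Let $\alpha_x$ be the fixed primitive of $f_x$, let $\beta_e$ be the fixed primitive of $g_e:=f_e+\alpha_x+\alpha_y$, and put $r_e(f):=\beta_e(w_0)$.

Suppose that $f$ is exact and sparse. By \eqref{eq:components} and Theorem~\ref{thm:expanders}(b), $\delta\alpha_x=f_x$ and $|\alpha_x|\leq\kappa\theta N$. Since $\delta f_e=f_x+f_y$, the cochain $g_e$ is a cocycle, and $|g_e|\leq3\kappa\theta N\leq\mu N$. It is a coboundary by Theorem~\ref{thm:expanders}(c). Hence $\delta\beta_e=g_e$ and $|\beta_e|\leq3\kappa^2\theta N$.

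For a square $\sigma$ put $h:=f_\sigma+\sum_{e\subset\sigma}\beta_e\in C^0(K)$. By \eqref{eq:components},
\[
\delta h=\sum_{e=xy\subset\sigma}(a_x+a_y+\alpha_x+\alpha_y)=0,
\]
because every corner of $\sigma$ occurs twice. As $K$ is connected, $h$ is constant. Finally, $|h|\leq13\kappa^2\theta N<N$, so $h=0$. Evaluation at $w_0$ gives the claim.
\end{proof}

\begin{proposition}\label{prop:robust}
Put $\eta_1:=(\theta/D)^{1/2}$. For every integer $R\geq1$ one can choose $P$ and $K$ with the following property. For every orientation of $Y$, every Clifford system on $Y$ and every state $\psi$ of range $R$ on $Y$, some face $F$ satisfies $\|B(\partial F)\psi-\psi\|>\eta_1$.
\end{proposition}

\begin{proof}
Take $P:=P_{R+1}$. The complex $K$ is chosen in Step~2, in terms of $R$ alone. Suppose that $\|B(\partial F)\psi-\psi\|\leq\eta_1$ for every face.

\emph{Step 1. The outcomes are exact.} The operators $B(\partial F)$ commute. For a function $f$ on the faces, let $\Pi_f$ be the projection onto the subspace where $B(\partial F)=(-1)^{f(F)}$ for every $F$. Suppose that $\Pi_f\neq0$. By Lemma~\ref{lem:loops}(b), the assignment $\partial F\mapsto f(F)$ extends to a linear form on the subspace of $Z_1(Y)$ spanned by the boundaries of the faces. Extending it to all $1$-chains shows that $f$ is exact.

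\emph{Step 2. The outcomes are almost always sparse.} Let $f$ be random, with law $\|\Pi_f\psi\|^2$. For every face, $f(F)=1$ has probability at most $\eta_1^2/4$. There are at most $DN$ faces above a cell $\pi$ of $P$, so the mean of $|f_\pi|$ is at most $\theta N/4$. By \eqref{eq:factorization}, the values of $f$ on two faces at distance greater than $2R$ are independent. The number of faces within distance $2R$ of a given face is bounded by a number $k$ that depends only on $D$ and $R$. Hence the variance of $|f_\pi|$ is at most $kDN$, and Chebyshev's inequality gives
\[
\Pr\bigl(|f_\pi|>\theta N\bigr)\leq\frac{2kD}{\theta^2N}.
\]
The number of cells of $P$ depends only on $R$. We choose $N$ so large that, by the union bound, $f$ is sparse with probability at least $99/100$.

\emph{Step 3. Recording the correction.} Group the sites above each vertex of $P$ into a single site. The projection from $Y$ to $P$ does not increase distances, so $\psi$ has range $R$ for the maximum metric of $P$. For every edge $e$ of $P$, add a qubit in the state $|0\rangle$ at one endpoint $x_e$ of $e$, with Pauli operators $\mathsf X_e$ and $\mathsf Z_e$. The unitary
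\[
\sum_f\Pi_f\otimes\mathsf X_e^{\,r_e(f)}
\]
is supported on the two endpoints of $e$, because $r_e$ involves only faces whose vertices lie above them. These unitaries commute, so their product has range $1$. Therefore
\[
\psi':=\sum_f\Pi_f\psi\otimes\bigotimes_e|r_e(f)\rangle
\]
is a state of range $R+1$ on $P$.

\emph{Step 4. The corrected layer.} Give $P$ the orientation of the layer $P\times\{w_0\}$. For $e=xy$, let $c'_{xy}$ be the operator $c_{(x,w_0)(y,w_0)}$, multiplied by $\mathsf Z_e$ if $x=x_e$. This is a Clifford system on $P$, and its loop operator on a square $\sigma$ is
\[
B'(\partial\sigma)=B\bigl(\partial(\sigma\times\{w_0\})\bigr)\prod_{e\subset\sigma}\mathsf Z_e .
\]
By Step~1 and Lemma~\ref{lem:decoder}, it fixes every summand of $\psi'$ for which $f$ is sparse. The same holds for $B'(\partial Q_\pm)$, which is the product of the operators $B'(\partial\sigma)$ over $\sigma\subset Q_\pm$ by Lemma~\ref{lem:loops}(b). By Step~2 we get $\|B'(\partial Q_\pm)\psi'-\psi'\|^2\leq4/100$, which contradicts Lemma~\ref{lem:torus}.
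\end{proof}

%======================================================================
\section{Cycle tests and the proof of Theorem~\ref{thm:network}}\label{sec:tests}

The observables of a strategy need not satisfy any algebraic relation. In this section we show that the cycle tests force the relations of a Clifford system, up to a local isometry and a small error.

Let $Y$ be as in Section~\ref{sec:product}. Let $\Lambda$ be the graph on the same vertices in which two distinct vertices are adjacent when their distance in $Y$ is at most $4$. Its degree is at most $\Delta:=(D+4)^5$. The ball $S_v$ of radius $2$ around $v$ in $Y$ is a clique of $\Lambda$, and it has at least $13$ vertices, as does such a ball in the square lattice. The boundary of every face is a short cycle of $\Lambda$. In this section the word \emph{neighbor} refers to $Y$.

Fix an orientation of $\Lambda$, a number $\eta>0$ and a strategy such that $\|L_C\psi-\psi\|\leq\eta$ for every short cycle $C$. We write $O(\eta)$ for a quantity bounded by $\eta$ times a constant that depends only on $D$. For unitaries $X$ and $X'$ we write $X\approx X'$ if $\|(X-X')\psi\|=O(\eta)$. Every chain of such relations below has length bounded in terms of $D$. Put
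\[
O^v_{uw}:=s(u,w)\,O^v(\{u,w\})=-O^v_{wu}.
\]
By \eqref{eq:sign} and \eqref{eq:LC}, the hypothesis reads
\begin{equation}\label{eq:test}
L_C=-\prod_{k=1}^{\ell}s(v_k,v_{k+1})\,O^{v_k}_{v_{k-1}v_{k+1}}\approx1 .
\end{equation}

\subsection{Approximate relations}

A relation $X\approx X'$ can be multiplied on the left by any unitary. If $X$ and $X'$ are supported at $v$, it can also be multiplied on the right by $O^v_{uw}$. Indeed, the test of the triangle $(u,v,w)$ gives $O^v_{uw}\approx O'$ for a unitary $O'$ supported on $\{u,w\}$, and then
\[
XO^v_{uw}\approx XO'=O'X\approx O'X'=X'O'\approx X'O^v_{uw}.
\]
Hence a relation between operators at $v$ can be used inside any word of bounded length in the observables of $v$.

For a triple $t=(u_1,u_2,u_3)$ of distinct vertices that forms a clique of size four with $v$, put
\[
W^v_t:=O^v_{u_1u_2}O^v_{u_2u_3}O^v_{u_3u_1}.
\]
For every vertex $v$ choose a triple $t_v$ of distinct neighbors and a vertex $v^\circ$ at distance $2$ from $v$ in $Y$. For a neighbor $u$ of $v$ put
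\[
Z_v:=\ii\,W^v_{t_v},\qquad \Gamma_{vu}:=O^v_{v^\circ u}.
\]

\begin{lemma}\label{lem:relations}
Let $u$ and $w$ be distinct neighbors of $v$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $Z_v\approx Z_u$, $Z_v^2\approx1$ and $Z_v\Gamma_{vu}\approx\Gamma_{vu}Z_v$.
\item We have $O^v_{uw}\approx\ii\,Z_v\Gamma_{vu}\Gamma_{vw}$ and $\Gamma_{vu}\Gamma_{vw}\approx-\Gamma_{vw}\Gamma_{vu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All the vertices in this proof belong to the clique $S_v$. For $t=(u_1,u_2,u_3)$ put $\bar t:=(u_1,u_3,u_2)$. By antisymmetry,
\begin{equation}\label{eq:inverse}
(W^x_t)^{-1}=-W^x_{\bar t}.
\end{equation}

\emph{Step 1. The operators $W$ agree on $\psi$.} We claim that
\begin{equation}\label{eq:W}
W^x_t\approx W^{x'}_{t'}
\end{equation}
for all choices of $(x,t)$ and $(x',t')$. Suppose first that $x$, $x'$ and the entries of $t=(u_1,u_2,u_3)$ and $t'=(u_1',u_2',u_3')$ are eight distinct vertices. The operators
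\[
\Theta_j:=s(x,u_j)\,s(u_j,u_j')\,s(u_j',x')\,O^{u_j}_{xu_j'}\,O^{u_j'}_{u_jx'}\qquad(j=1,2,3)
\]
are self-adjoint unitaries with disjoint supports, which avoid $x$ and $x'$. For the hexagon $C_{jk}:=(x,u_k,u_k',x',u_j',u_j)$, formula \eqref{eq:test} gives
\[
L_{C_{jk}}=-\,O^x_{u_ju_k}\,O^{x'}_{u_j'u_k'}\,\Theta_j\Theta_k .
\]
Here the path through $u_j$ is traversed backwards and contributes $-\Theta_j$, and the observable at $x'$ contributes a second sign. Multiplying three tests, we obtain
\[
1\approx L_{C_{12}}L_{C_{23}}L_{C_{31}}=-W^x_tW^{x'}_{t'} .
\]
By \eqref{eq:inverse} this gives $W^x_t\approx W^{x'}_{\overline{t'}}$. Since $t'$ is arbitrary, \eqref{eq:W} holds in this case. In general, the two choices involve at most eight of the $13$ or more vertices of $S_v$, and we compare both with a third choice that is disjoint from them.

\emph{Step 2. Proof of \textup{(a)}.} The relation $Z_v\approx Z_u$ is a case of \eqref{eq:W}, because $u$ and the entries of $t_u$ lie in $S_v$. By \eqref{eq:inverse} and \eqref{eq:W} we have $(W^v_{t_v})^{-1}\approx-W^v_{t_v}$, and hence $Z_v^2\approx1$. The exact identity
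\[
\Gamma_{vu}\,W^v_{(v^\circ,u,w)}=W^v_{(u,w,v^\circ)}\,\Gamma_{vu}
\]
and \eqref{eq:W} give the last relation.

\emph{Step 3. Proof of \textup{(b)}.} By definition, $W^v_{(v^\circ,u,w)}=-\Gamma_{vu}O^v_{uw}\Gamma_{vw}$. Therefore, by \eqref{eq:W} and (a),
\[
O^v_{uw}=-\Gamma_{vu}W^v_{(v^\circ,u,w)}\Gamma_{vw}\approx\ii\,\Gamma_{vu}Z_v\Gamma_{vw}\approx\ii\,Z_v\Gamma_{vu}\Gamma_{vw}.
\]
The anticommutation relation now follows from $O^v_{uw}=-O^v_{wu}$.
\end{proof}

\subsection{Exact relations}

We pass from Lemma~\ref{lem:relations} to exact relations by the method of \cite{GH17}.

\begin{proposition}\label{prop:rounding}
There are isometries $V_v\colon\cH_v\to\cH_v\otimes\cK_v$ and a Clifford system on $Y$ such that the state $\psi_1:=(\bigotimes_vV_v)\psi$ satisfies
\[
\|B(\partial F)\psi_1-\psi_1\|\leq C_0\,\eta
\]
for every face $F$. The constant $C_0$ depends only on $D$.
\end{proposition}

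\begin{proof}
\emph{Step 1. The isometries.} Let $G_v$ be the group generated by two central involutions $J$ and $z$ and by an involution $g_u$ for each neighbor $u$ of $v$, with $g_ug_w=Jg_wg_u$ for $u\neq w$. After ordering the neighbors, every element has a unique normal form $J^iz^jg_{u_1}\cdots g_{u_k}$ with $i,j\in\{0,1\}$ and $u_1<\dots<u_k$. Define unitaries on $\cH_v$ by
\[
\Phi_v(J^iz^jg_{u_1}\cdots g_{u_k}):=(-1)^iZ_v^{\,j}\,\Gamma_{vu_1}\cdots\Gamma_{vu_k}.
\]
A product of two normal forms is reduced to a normal form in a number of steps bounded in terms of $D$. Hence Lemma~\ref{lem:relations} gives $\Phi_v(g)\Phi_v(h)\approx\Phi_v(gh)$ for all $g,h\in G_v$.

Let $\lambda_v(h)|g\rangle:=|gh^{-1}\rangle$ be the right regular representation of $G_v$, restricted to the invariant subspace $\cK_v$ on which $J$ acts as $-1$. Put
\[
V_v:=|G_v|^{-1/2}\sum_{g\in G_v}\Phi_v(g)\otimes|g\rangle .
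\]
This is an isometry, and its image lies in $\cH_v\otimes\cK_v$ because $\Phi_v(Jg)=-\Phi_v(g)$. Moreover,
\[
\lambda_v(h)V_v-V_v\Phi_v(h)=|G_v|^{-1/2}\sum_{g\in G_v}\bigl(\Phi_v(gh)-\Phi_v(g)\Phi_v(h)\bigr)\otimes|g\rangle ,
\]
and this operator sends $\psi$ to a vector of norm $O(\eta)$. Put $V:=\bigotimes_vV_v$. Replacing one factor at a time, we get, for at most four distinct vertices $v_k$ and elements $h_k\in G_{v_k}$,
\begin{equation}\label{eq:intertwine}
\Bigl\|\prod_k\lambda_{v_k}(h_k)\,\psi_1-V\prod_k\Phi_{v_k}(h_k)\,\psi\Bigr\|=O(\eta).
\end{equation}

\emph{Step 2. The Clifford system.} Put $z_v:=\lambda_v(z)$. Let $c_{vu}:=z_v\lambda_v(g_u)$ if $s(v,u)=1$, and let $c_{vu}:=\lambda_v(g_u)$ otherwise. This is a Clifford system on $Y$, and the operators $z_v$ commute with all its elements. By \eqref{eq:intertwine} and Lemma~\ref{lem:relations}(a), $\|(z_u-z_v)\psi_1\|=O(\eta)$ when $u$ and $v$ are neighbors.

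Let $C=(v_1,\dots,v_\ell)$ be the boundary of a face. In \eqref{eq:loop}, the edge $v_kv_{k+1}$ contributes exactly one of the factors $z_{v_k}$ and $z_{v_{k+1}}$. On $\psi_1$ we can replace that factor by $z_{v_k}$, with an error $O(\eta)$. Thus $B(C)\psi_1$ is within $O(\eta)$ of
\[
-\prod_{k=1}^{\ell}s(v_k,v_{k+1})\,\ii\,\lambda_{v_k}(z\,g_{v_{k-1}}g_{v_{k+1}})\,\psi_1 .
\]
By \eqref{eq:intertwine} and Lemma~\ref{lem:relations}(b), this vector is within $O(\eta)$ of $VL_C\psi$. By \eqref{eq:test}, the latter is within $\eta$ of $V\psi=\psi_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:network}}]
Put $\eta:=\eta_1/C_0$ and $\Delta:=(D+4)^5$. Given $T$, choose $P$ and $K$ by Proposition~\ref{prop:robust} for $R:=4T$, and let $\Lambda$ be the graph defined at the beginning of this section. Suppose that a strategy of range $T$ satisfies $\|L_C\psi-\psi\|\leq\eta$ for every short cycle. Its state has range $4T$ for the metric of $Y$, and so does the state $\psi_1$ of Proposition~\ref{prop:rounding}. Every face satisfies $\|B(\partial F)\psi_1-\psi_1\|\leq\eta_1$, contrary to Proposition~\ref{prop:robust}.
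\end{proof}

%======================================================================
\section{Cheaters and the proof of Theorem~\ref{thm:main}}\label{sec:cheaters}

It remains to turn a secure protocol for a fixed number of parties into a strategy on an arbitrary graph of bounded degree.

\begin{proposition}\label{prop:cover}
Let $\Delta\geq2$, and put $n:=\Delta^2+1$ and $m:=\binom{n-1}{2}$. Suppose that the cycle task for $n$ parties has an $\varepsilon$-secure unrestricted protocol with $T$ rounds. Then every graph $\Lambda$ of maximal degree at most $\Delta$ has an orientation and a strategy of range $T$ such that
\[
\|L_C\psi-\psi\|\leq20\,m^{5/2}\sqrt\varepsilon
\]
for every short cycle $C$.
\end{proposition}

\begin{proof}
By giving each party private ancillas, we can assume that its initial state is pure and that all its operations are unitaries controlled by its input. We can also assume that it obtains its output by measuring a self-adjoint unitary that does not depend on the input. This changes neither the outputs nor the states of the cheaters.

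\emph{Step 1. Running the protocol on $\Lambda$.} A greedy coloring gives a map $\chi$ from the vertices of $\Lambda$ to $\{1,\dots,n\}$ such that distinct vertices at distance at most $2$ have different colors. We orient $\Lambda$ by $s(u,v):=s(\chi(u),\chi(v))$. Place at each vertex $v$ a copy of the party $\chi(v)$. For $j\neq\chi(v)$, this copy exchanges its messages for the party $j$ with the unique adjacent vertex of color $j$, if there is one. Otherwise it exchanges them with a dummy, which stores what it receives and sends fixed pure states. The input of $v$ is held in a control register, prepared in the uniform superposition $|+\rangle$ of the $m$ possible inputs.

The site $v$ consists of this control register, the private space $\cL_v$ of the copy, and the registers of its dummies. Let $\psi$ be the global state just before the output measurements, and let $E_v$ be the output observable on $\cL_v$. Each round consists of unitaries on single sites and of commuting swaps of registers along edges. Hence $\psi$ has range $T$.

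\emph{Step 2. A clique sees a real execution.} Let $H$ be a clique of $\Lambda$, and let $q=(q_v)_{v\in H}$ be inputs for its vertices. Put
\[
\psi_H[q]:=m^{|H|/2}\Bigl(\bigotimes_{v\in H}\langle q_v|\Bigr)\psi .
\]
This unit vector is the final state of an execution of the $n$-party protocol in which the parties of $\chi(H)$ are honest and have the inputs $q$. In that execution the cheaters simulate all the dummies and all the copies outside $H$, together with their control registers. Indeed, the vertices of $H$ have distinct colors, and any two of them exchange their messages directly, as honest parties do. For $v\in H$ and $j\notin\chi(H)$, the messages of $v$ for the party $j$ are exchanged with a dummy or with a copy outside $H$, and the cheater $j$ relays them to and from the simulation. The strategy of the cheaters does not depend on $q$.

\emph{Step 3. Changing an input.} Take $H=\{v\}$, and write $\psi_v[q]$ for the vector of Step~2. The cheaters hold everything except $\cL_v$. By privacy, their reduced states in $\psi_v[p]$ and $\psi_v[q]$ are at trace distance at most $\varepsilon$, for any two inputs $p$ and $q$. By the Fuchs--van de Graaf inequality and Uhlmann's theorem \cite[Theorems~3.33 and~3.22]{Wat18}, there is a unitary $U^v_{p,q}$ on $\cL_v$ such that $\langle\psi_v[q],U^v_{p,q}\psi_v[p]\rangle\geq1-\varepsilon$. Thus $\|U^v_{p,q}\psi_v[p]-\psi_v[q]\|^2\leq2\varepsilon$. Define two operators at the site $v$ by
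\[
S^v_q:=\sum_p|p\rangle\langle p|\otimes U^v_{p,q},\qquad \Xi^v_q:=\sqrt m\,|+\rangle\langle q|\otimes1 .
\]
The first is unitary, and the second has norm $\sqrt m$. Since $\psi=m^{-1/2}\sum_p|p\rangle\otimes\psi_v[p]$ and $\Xi^v_q\psi=m^{-1/2}\sum_p|p\rangle\otimes\psi_v[q]$, we have
\begin{equation}\label{eq:switch}
\|(S^v_q-\Xi^v_q)\psi\|\leq\sqrt{2\varepsilon}.
\end{equation}
The observables of our strategy are
\[
O^v(\{u,w\}):=(S^v_q)^*E_vS^v_q,\qquad q:=\{\chi(u),\chi(w)\}.
\]

\emph{Step 4. The tests.} Let $C=(v_1,\dots,v_\ell)$ be a short cycle, with vertex set $H$, and put $q_{v_k}:=\{\chi(v_{k-1}),\chi(v_{k+1})\}$. These inputs fit the cycle $\chi(C)$ of parties, whose sign is $\sgn(C)$. Put
\[
S:=\prod_{v\in H}S^v_{q_v},\qquad \Xi:=\prod_{v\in H}\Xi^v_{q_v},\qquad E:=\sgn(C)\prod_{v\in H}E_v .
\]
Then $L_C=S^*ES$ and $\Xi\psi=|+\rangle^{\otimes\ell}\otimes\psi_H[q]$. By Step~2 and correctness, $\|(E-1)\Xi\psi\|\leq2\sqrt\varepsilon$. The factors of $S$ and $\Xi$ at different sites commute. Replacing them one at a time and using \eqref{eq:switch}, we get $\|(S-\Xi)\psi\|\leq6m^{5/2}\sqrt{2\varepsilon}$. Therefore
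\[
\|L_C\psi-\psi\|=\|(E-1)S\psi\|\leq2\sqrt\varepsilon+12\,m^{5/2}\sqrt{2\varepsilon}\leq20\,m^{5/2}\sqrt\varepsilon .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}(b)}]
Let $\Delta$ and $\eta$ be the constants of Theorem~\ref{thm:network}, and put
\[
n_0:=\Delta^2+1,\qquad m:=\binom{n_0-1}{2},\qquad \varepsilon_0:=\frac{\eta^2}{400\,m^5}.
\]
Suppose that, for some $n\geq n_0$, there is an $\varepsilon_0$-secure unrestricted protocol with $T$ rounds. We can assume that $T\geq1$. Let each of the first $n_0$ parties discard its messages for the remaining parties and replace their messages by fixed states. This gives an $\varepsilon_0$-secure protocol for $n_0$ parties, because each of its executions is an execution of the original protocol in which the remaining parties cheat. Apply Proposition~\ref{prop:cover} to the graph $\Lambda$ that Theorem~\ref{thm:network} provides for this $T$. We obtain a strategy of range $T$ with $\|L_C\psi-\psi\|\leq\eta$ for every short cycle, which is a contradiction.
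\end{proof}

\begin{thebibliography}{SBMW19}

\bibitem[ABN23]{ABN23}
A.~Anshu, N.~P.~Breuckmann and C.~Nirkhe, \emph{NLTS Hamiltonians from good quantum codes}, Proc.\ 55th ACM Symposium on Theory of Computing, 2023.

\bibitem[BGW88]{BGW88}
M.~Ben-Or, S.~Goldwasser and A.~Wigderson, \emph{Completeness theorems for non-cryptographic fault-tolerant distributed computation}, Proc.\ 20th ACM Symposium on Theory of Computing, 1988, 1--10.

\bibitem[BK02]{BK02}
S.~Bravyi and A.~Kitaev, \emph{Fermionic quantum computation}, Ann.\ Physics \textbf{298} (2002), 210--226.

\bibitem[DR90]{DR90}
S.~Doplicher and J.~E.~Roberts, \emph{Why there is a field algebra with a compact gauge group describing the superselection structure in particle physics}, Comm.\ Math.\ Phys.\ \textbf{131} (1990), 51--107.

\bibitem[EK24]{EK24}
S.~Evra and T.~Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, J.~Amer.\ Math.\ Soc.\ \textbf{37} (2024), 39--68; arXiv:1510.00839v3.

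\bibitem[FLM86]{FLM86}
M.~J.~Fischer, N.~A.~Lynch and M.~Merritt, \emph{Easy impossibility proofs for distributed consensus problems}, Distrib.\ Comput.\ \textbf{1} (1986), 26--39.

\bibitem[GH17]{GH17}
W.~T.~Gowers and O.~Hatami, \emph{Inverse and stability theorems for approximate representations of finite groups}, Sb.\ Math.\ \textbf{208} (2017), 1784--1817.

\bibitem[Gua25]{Gua25}
T.~Guaita, \emph{On the locality of qubit encodings of local fermionic modes}, Quantum \textbf{9} (2025), 1644.

\bibitem[KKL16]{KKL16}
T.~Kaufman, D.~Kazhdan and A.~Lubotzky, \emph{Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom.\ Funct.\ Anal.\ \textbf{26} (2016), 250--287; arXiv:1409.1397.

\bibitem[KMP04]{KMP04}
A.~Kitaev, D.~Mayers and J.~Preskill, \emph{Superselection rules and quantum protocols}, Phys.\ Rev.~A \textbf{69} (2004), 052326; arXiv:quant-ph/0310088.

\bibitem[LC97]{LC97}
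H.-K.~Lo and H.~F.~Chau, \emph{Is quantum bit commitment really possible?}, Phys.\ Rev.\ Lett.\ \textbf{78} (1997), 3410--3413.

\bibitem[LLY24]{LLY24}
Z.~Li, D.~Lee and B.~Yoshida, \emph{How much entanglement is needed for topological codes and mixed states with anomalous symmetry?}, arXiv:2405.07970.

\bibitem[Lo97]{Lo97}
H.-K.~Lo, \emph{Insecurity of quantum secure computations}, Phys.\ Rev.~A \textbf{56} (1997), 1154--1162.

\bibitem[LW03]{LW03}
M.~Levin and X.-G.~Wen, \emph{Fermions, strings, and gauge fields in lattice spin models}, Phys.\ Rev.~B \textbf{67} (2003), 245316.

\bibitem[May97]{May97}
D.~Mayers, \emph{Unconditionally secure quantum bit commitment is impossible}, Phys.\ Rev.\ Lett.\ \textbf{78} (1997), 3414--3417.

\bibitem[MK+26]{MK+26}
F.~Moradi Kalarde, S.~Boreiri, X.~Xu, L.~Tendick, S.~Beigi, P.~Perinotti, T.~Guaita and M.-O.~Renou, \emph{Fermions are fundamentally more nonlocal than bosons}, arXiv:2606.12363.

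\bibitem[MMR26]{MMR26}
F.~Moradi Kalarde, L.~Mu\~necas Tom\'as and M.-O.~Renou, \emph{Self-testing in fermionic networks}, arXiv:2611.25074.

\bibitem[SBMW19]{SBMW19}
K.~Setia, S.~Bravyi, A.~Mezzacapo and J.~D.~Whitfield, \emph{Superfast encodings for fermionic quantum simulation}, Phys.\ Rev.\ Research \textbf{1} (2019), 033033; arXiv:1810.05274.

\bibitem[Wat18]{Wat18}
J.~Watrous, \emph{The theory of quantum information}, Cambridge University Press, 2018.

\bibitem[ZC+25]{ZC+25}
S.-T.~Zhou, M.~Cheng, T.~Rakovszky, C.~von Keyserlingk and T.~D.~Ellison, \emph{Finite-temperature quantum topological order in three dimensions}, arXiv:2503.02928.

\end{thebibliography}

\end{document}
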